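\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}

\DeclareMathOperator{\crk}{cr}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title[Coincidence rank via renormalisation]
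{Coincidence rank of homological Pisot inflations\\[2mm]
 via renormalisation:\ A sharp divisibility law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A primitive inflation rule on the line is homological Pisot when its
  multiplier $\lambda$ is a Pisot number whose degree equals the
  dimension of the first rational \v{C}ech cohomology of the hull. We
  show that the coincidence rank of such a rule divides a power of
  $\lambda$ in the ring $\ZZ[\lambda]$. This proves the coincidence
  rank conjecture of Barge, Bruin, Jones and Sadun in a stronger form.
  In particular, every unimodular homological Pisot inflation has pure
  point spectrum. The proof lifts the inflation
  of tiles to a group ring and then takes a $p$-adic limit. A family
  of twisted extensions shows that the divisibility law is optimal.
\end{abstract}

\maketitle

\section{Introduction}

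When the multiplier $\lambda$ of a primitive inflation rule on the
line is a Pisot--Vijayaraghavan (PV) number, the tiling flow covers
its maximal equicontinuous factor with a finite generic multiplicity.
This number is the \emph{coincidence rank}. It is a descendant of
Dekking's column number \cite{Dek}, and it equals $1$ precisely when
the spectrum is pure point \cite{BKw,BKe}. Larger values occur even
when $\lambda$ is a unit, as the twisted silver mean chain of Baake
and G\"{a}hler \cite{BG} shows. Some further hypothesis is thus needed
to exclude mixed spectrum.

The classical choice, irreducibility of the substitution matrix,
depends on how the tiles are labelled and is not a property of the
hull. For this reason, Barge, Bruin, Jones and Sadun \cite{BBJS}
introduced a topological condition. They call a rule
\emph{homological Pisot} if $\lambda$ is a PV number of degree $d$ and
the first rational \v{C}ech cohomology of the hull has dimension $d$,
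which is the smallest possible value. The number of letters is
arbitrary here. They found non-unimodular examples with coincidence
rank $3$, and conjectured that the coincidence rank of a homological
Pisot rule always divides a power of the norm of $\lambda$. This is
the \emph{coincidence rank conjecture}. For units, it predicts pure
point spectrum, and this case is known as the \emph{homological Pisot
conjecture}; see \cite{ABBLS} for a survey.

To the best of our knowledge, two cases have been settled. Degree
$d=1$ was treated in \cite{BBJS}. Coincidence rank $2$ is due to Barge
\cite{Ba15}, who showed that the cohomology then has dimension at
least $2d-1$ if the norm is odd. Apart from this, pure point spectrum
has been established for various special families
\cite{HS,Ba16,Ba18}.

Below, we prove the conjecture for all degrees and all coincidence
ranks, and obtain more than was conjectured. The coincidence rank
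divides a power of $\lambda$ \emph{itself}, so each of its prime
factors divides \emph{all} non-leading coefficients of the minimal
polynomial of $\lambda$, not only the constant one
(Corollary~\ref{coro:main}). Conversely, every integer $q\ge 2$ that
divides a power of $\lambda$ divides the coincidence rank of some
homological Pisot rule whose multiplier is a power of $\lambda$
(Theorem~\ref{thm:converse}).

Our approach is related to the method of \cite{BG}, which was developed
further in \cite{BGM,BGKMM}. With natural tile lengths, the
correlations between pairs of tiles obey an exact renormalisation
relation. It closes on finitely many distances, and it is governed by
the Fourier matrix of the inflation. We work with the eventual
coincidences of two tiles, which obey the transposed relation, and keep all coefficients integral. The
Fourier matrix then acts over a group ring, where it can be iterated
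in a $p$-adic topology. In the limit, everything that is invisible in
cohomology modulo $p$ disappears. Several ingredients are
borrowed. Overlaps of tiles go back to Solomyak \cite{Sol},
their stable classes to Barge and Kwapisz \cite{BKw}, and the action
of an inflation on formal sums of tiles to Arnoux and Ito \cite{AI}.
The $p$-adic limit is modelled on Hida's ordinary projector
\cite{Hida}.

Section~\ref{sec:prelim} collects the known facts that we need. The
proof then takes three steps. We express the coincidence rank through
stacks of tiles in Section~\ref{sec:stacks}, derive a renormalisation
identity from a recurrent stack in Section~\ref{sec:ring}, and pass to
the limit in Section~\ref{sec:limit}. The examples for the converse
are constructed in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\varrho$ is a primitive, aperiodic substitution on $n$
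letters with substitution matrix $M$; see \cite{TAO} for background.
Its Perron--Frobenius eigenvalue $\lambda$ is a PV number of degree
$d\ge 1$, with minimal polynomial $\chi$. Every power of $\lambda$ is
then a PV number of the same degree. We take tile lengths
$\ell_a\in\QQ(\lambda)$ from a positive left eigenvector of $M$. They
generate a free Abelian group $L\subset\QQ(\lambda)$ of rank $d$, with
$\lambda L\subset L$.

The tile $(z,a)$ is the interval $[z,z+\ell_a]$ with label $a$, and
endpoints of tiles are called \emph{vertices}. We also write $\varrho$
for the inflation of tiles and tilings. By recognisability \cite{Mos},
it is a homeomorphism of the hull $\Omega$, with
$\varrho(T-t)=\varrho(T)-\lambda t$. A \emph{fibre} always means a
fibre of the map from $\Omega$ to its maximal equicontinuous factor.
Two tilings lie in the same fibre if and only if all continuous
eigenfunctions agree on them, so $\varrho$ permutes the fibres. The
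coincidence rank $\crk$ is the minimal cardinality of a fibre. We need
the following results of Barge and Kellendonk \cite{BKe}; see also the
summary in \cite{Ba15}.

\begin{prop}\label{prop:known}
  Under our standing assumptions, the following properties hold.
\begin{enumerate}
\item The number\/ $\crk$ is finite, and the translation action on\/
  $\Omega$ has pure point spectrum if and only if\/ $\crk=1$.
\item In every fibre, the maximal number of tilings no two of which
  share a tile is\/ $\crk$.
\item If\/ $T$ and\/ $T'$ lie in the same fibre, there are\/
  $T_1,T_2\in\Omega$ such that each of the pairs\/ $(T,T_1)$,
  $(T_1,T_2)$ and\/ $(T_2,T')$ shares a tile. In particular, all
  vertices of\/ $T$ and\/ $T'$ lie in a single coset of\/ $L$. \qed
\end{enumerate}
\end{prop}

The last property is a weak form of their theorem that tilings in one
fibre are strongly regionally proximal.

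A substitution is \emph{proper} if all words $\varrho(a)$ have the
same first letter, and all have the same last letter. In this case,
there is a tiling $T^{*}$ such that $\varrho^N(T)\to T^{*}$ for every
$T\in\Omega$ with a vertex at $0$. Moreover, the rule forces its
border, and $\Omega$ is the inverse limit of a wedge of $n$ circles
\cite{AP}. For any field $\KK$, this gives
\begin{equation}\label{eq:cohom}
   \dim \check{H}^1(\Omega;\KK) \, = \,
   \text{eventual rank of $M$ over $\KK$},
\end{equation}
where the \emph{eventual rank} is the rank of all large powers. The
next reduction is standard; compare \cite{DHS}.

\begin{lemma}\label{lem:proper}
  The flow on\/ $\Omega$ is topologically conjugate to the flow on the
  hull of a primitive and proper inflation rule whose multiplier is a
  power of\/ $\lambda$.
\end{lemma}
\begin{proof}
  After passing to a power, there is a legal word $ab$ such that
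  $\varrho(a)$ ends with $a$ and $\varrho(b)$ begins with $b$. Cut
  each tiling at all vertices with $a$ on the left and $b$ on the
  right. By repetitivity, finitely many kinds of pieces arise, and we
  take them as new prototiles. This is a local operation with a local
  inverse. Since $\varrho$ maps cuts to cuts, it induces a primitive
  inflation of the pieces. For any piece $w$, the word $\varrho^N(w)$
  begins with $\varrho^N(b)$ and ends with $\varrho^N(a)$. Both
  contain a cut for large $N$, so a power of the new rule is proper.
\end{proof}

For a prime $p$, let $d_p$ be the eventual rank of multiplication by
$\lambda$ on $L/pL$. This is the number of non-zero roots of $\chi$ in
$\overline{\FF}_p$, counted with multiplicity, and it does not change
when $\lambda$ is replaced by a power. Clearly, $d_p=0$ means that
$\chi(X)\equiv X^d \bmod p$. We say that a positive integer $q$
\emph{divides a power of} $\lambda$ if $\lambda^k\in q\,\ZZ[\lambda]$
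for some $k$. This holds if and only if $d_p=0$ for every prime factor
$p$ of $q$.

\section{Step 1: Stacks of tiles}\label{sec:stacks}

From here up to Proposition~\ref{prop:padic}, we assume that $\varrho$
is proper. Unless it is taken from a given tiling, a \emph{tile} now
means a tile $(z,a)$ with $z\in L$.

A tuple $(e_1,\dots,e_k)$ of tiles \emph{overlaps} if the supports of
its entries intersect in an interval $J$ of positive length. A
\emph{descendant} of generation $N\ge 0$ is an overlapping tuple
$(e'_1,\dots,e'_k)$ with $e'_i\in\varrho^N(e_i)$ for all $i$. The
intervals of these descendants have disjoint interiors and bounded
lengths, and their union is $\lambda^N J$. The following familiar
observation provides the finite, closed part of the renormalisation.

\begin{lemma}\label{lem:finite}
  There is a finite set\/ $Z\subset L$ with the following property.
  For any two tiles\/ $e_1$, $e_2$ and all sufficiently large\/ $N$,
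  the left endpoints of any two overlapping tiles from\/
  $\varrho^N(e_1)$ and\/ $\varrho^N(e_2)$ differ by an element of\/
  $Z$.
\end{lemma}
\begin{proof}
  The difference has the form
  $\lambda^N z+\sum_{i<N}\lambda^i(u_i-u'_i)$, where $z\in L$ is fixed
  and the $u_i,u'_i$ come from the finite set of offsets of tiles in
  their supertiles. It is bounded by $\max_a\ell_a$ in modulus. By the
  PV property, its images under the other embeddings of $\QQ(\lambda)$
  are bounded by a constant that depends on $\varrho$ only, once $N$
  is large. Only finitely many elements of $L$ satisfy these bounds.
\end{proof}

Let $t\in\RR\setminus\QQ(\lambda)$. If a tile $e$ covers $t$, exactly
one tile of $\varrho^N(e)$ covers $\lambda^N t$. We call two tiles
that cover $t$ \emph{equivalent at} $t$ if they lead to the same tile
in this way for some $N$, and hence for all larger $N$. Let $K_t$ be
the set of equivalence classes. Translation by $z\in L$ gives a
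bijection $K_t\to K_{t+z}$, written as $\kappa\mapsto\kappa+z$, and
inflation gives an injection $K_t\to K_{\lambda t}$, written as
$\kappa\mapsto\varrho\kappa$.

A \emph{stack} of height $k$ is an overlapping $k$-tuple whose entries
are pairwise inequivalent at every $t\in J\setminus\QQ(\lambda)$.
Equivalently, none of its descendants has two equal entries.
Descendants of stacks are stacks, so Lemma~\ref{lem:finite} bounds the
height by $n\card(Z)$. Let $m$ denote the maximal height of a stack.

\begin{lemma}\label{lem:rank}
  One has\/ $m=\crk$.
\end{lemma}
\begin{proof}
  Take a fibre with exactly $\crk$ elements. By
  Proposition~\ref{prop:known}(3), we may translate it so that all its
  vertices lie in $L$. Its image under any $\varrho^N$ is a fibre of
  the same cardinality, so no two tilings in this image share a tile,
  by Proposition~\ref{prop:known}(2). The $\crk$ tiles that cover a
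  given $t\notin\QQ(\lambda)$ thus form a stack, and $\crk\le m$.

  For the converse, let $f$ be a continuous eigenfunction, with
  $\lvert f\rvert=1$ and $f(T-t)=\ee^{2\pi\ii\xi t}f(T)$. If $T$ has a
  vertex at $z$, then $\varrho^N(T)-\lambda^Nz\to T^{*}$, so
  $\ee^{2\pi\ii\xi\lambda^Nz}f(\varrho^N(T))\to f(T^{*})$. Comparing
  the two endpoints of a tile, we get
  $\ee^{2\pi\ii\xi\lambda^N\ell_a}\to 1$ for all $a$. Consequently,
\begin{equation}\label{eq:eigen}
   f\bigl(\varrho^N(T)\bigr)\,\longrightarrow\, f(T^{*})
   \quad\text{for every $T\in\Omega$ with vertices in $L$.}
\end{equation}
  Now, let $(e_1,\dots,e_m)$ be a stack, let $t$ be an interior point
  of its interval, and choose $T_i\in\Omega$ with $e_i\in T_i$. Along
  a subsequence, the $m$ tilings $\varrho^N(T_i)-\lambda^Nt$ converge.
  By Eq.~\eqref{eq:eigen}, the limits lie in one fibre. On any bounded
  region and for large $N$, no two of the approximating tilings share
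  a tile, and the offsets between their overlapping tiles lie in the
  finite set $Z$. So no two of the limits share a tile, and
  $m\le\crk$ follows from Proposition~\ref{prop:known}(2).
\end{proof}

\begin{lemma}\label{lem:generic}
  There is a dense set\/ $\Theta\subset\RR\setminus\QQ(\lambda)$ with\/
  $\Theta+L=\Theta=\lambda\Theta$ such that\/ $\card(K_t)=m$ for all\/
  $t\in\Theta$. In particular, $K_t\to K_{\lambda t}$ is a bijection
  for\/ $t\in\Theta$.
\end{lemma}
\begin{proof}
  Consider an overlapping $(m+1)$-tuple with interval $J$. None of its
  descendants is a stack, so each of them has a descendant with two
  equal entries. After rescaling, the intervals of the latter are
  dense in $J$. The points of $J$ at which the $m+1$ tiles are
  pairwise inequivalent thus form a nowhere dense set. Remove from
  $\RR$ the set $\QQ(\lambda)$ and these countably many nowhere dense
  sets, together with their images under the countable group generated
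  by $t\mapsto\lambda t$ and the translations from $L$. The remaining
  set $\Theta$ is invariant, it is dense by Baire's theorem, and
  $\card(K_t)\le m$ holds on it.

  If $J$ is the interval of a stack of height $m$, its descendants
  show that $\card(K_t)\ge m$ for all
  $t\in\lambda^NJ\setminus\QQ(\lambda)$. Since $\lambda^NJ+L=\RR$ for
  large $N$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:recurrent}
  There is a stack\/ $S$ of height\/ $m$ such that two distinct
  translates of\/ $S$ are descendants of\/ $S$ of the same generation.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:finite}, the descendants of a given stack of
  height $m$ fall into finitely many translation classes. Among them,
  choose $S$ so that the set of classes of its own descendants is
  minimal. Then, there is an $N_0$ such that every descendant of $S$
  has a translate of $S$ as a descendant of generation at most $N_0$.
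  In some generation, $S$ has more than $N_0+1$ descendants. Two of
  them lead to translates of $S$ after the same number of steps. These
  translates are distinct, as their intervals have disjoint interiors.
\end{proof}

Passing to a power of $\varrho$ changes neither the equivalence
classes nor the stacks. We may thus fix a stack $S=(e_1,\dots,e_m)$
and elements $w\ne w'$ of $L$ such that $S+w$ and $S+w'$ are
descendants of $S$ of generation $1$.

\section{Step 2: Renormalisation over the group ring}\label{sec:ring}

Let $\varLambda=\ZZ[L]$ be the group ring of $L$, with monomials $x^z$
for $z\in L$. It is a ring of Laurent polynomials in $d$ variables.
Let $\varepsilon\colon\varLambda\to\ZZ$ be the augmentation,
$\varepsilon(x^z)=1$. Its kernel $I$ is generated by the elements
$1-x^{\ell_a}$, because the $\ell_a$ generate $L$. Define the ring
endomorphism $B$ of $\varLambda$ by $B(x^z)=x^{\lambda z}$. A
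\emph{$B$-module} is a $\varLambda$-module with an additive self-map,
again called $B$, such that
\[
   B(x^z f)\,=\,x^{\lambda z}B(f).
\]
A \emph{morphism} is a $\varLambda$-linear map that commutes with $B$.

The basic example is the group $\cC$ of \emph{chains}, meaning finite
integer combinations of tiles. Here, $x^z$ translates by $z$, and
$B(e)$ is the sum of the tiles in $\varrho(e)$. The module $\cC$ is
free with basis $(0,a)$. In this basis, $B$ is given by the Fourier
matrix of \cite{BG}, with $x^z$ in place of $\ee^{2\pi\ii kz}$, and it
reduces to $M$ modulo $I$. The total length $\delta\colon\cC\to L$,
with $\delta(z,a)=\ell_a$, is a morphism if we let $x^z$ act trivially
on $L$ and $B$ as multiplication by $\lambda$.

Next, consider the set
$\cP=\{(t,\kappa)\mid t\in\Theta,\ \kappa\in K_t\}$, which has $m$
points over each $t\in\Theta$. Let $\cF$ be the group of all functions
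$f\colon\cP\to\ZZ$ that vanish for $t$ near $-\infty$ and equal a
constant $v(f)$ for $t$ near $+\infty$. By Lemma~\ref{lem:generic},
the formulas
\[
   (x^zf)(t+z,\kappa+z)\,=\,f(t,\kappa)
   \quad\text{and}\quad
   (Bf)(\lambda t,\varrho\kappa)\,=\,f(t,\kappa)
\]
turn $\cF$ into a $B$-module. Clearly, $v(x^zf)=v(Bf)=v(f)$. For a
prime $p$, we define $\cF_p$ in the same way with values in $\FF_p$.

\begin{lemma}\label{lem:torsion}
  The module\/ $\cF$ is torsion-free over\/ $\varLambda$, and\/
  $\cF_p$ is torsion-free over\/ $\varLambda/p\varLambda$.
\end{lemma}
\begin{proof}
  Let $f\ne 0$, and let $t_0>-\infty$ be the infimum of all $t$ such
  that $f(t,\kappa)\ne 0$ for some $\kappa$. Let
  $r=\sum_z r_zx^z\ne 0$, and let $z_0$ be the smallest real number
  with $r_{z_0}\ne 0$. If $f(t,\kappa)\ne 0$ and $t$ is close enough
  to $t_0$, then $(rf)(t+z_0,\kappa+z_0)=r_{z_0}f(t,\kappa)\ne 0$.
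\end{proof}

For a tile $e$, define $\Phi(e)\in\cF$ by $\Phi(e)(t,\kappa)=1$ if $e$
belongs to the class $\kappa\in K_t$, and $\Phi(e)(t,\kappa)=0$
otherwise. By the definition of $\kappa+z$ and $\varrho\kappa$, the
linear extension $\Phi\colon\cC\to\cF$ is a morphism, so
\begin{equation}\label{eq:reno}
   B\,\Phi(e)\,=\sum_{e'\in\varrho(e)}\Phi(e').
\end{equation}
Moreover, $v\circ\Phi=0$.

\begin{remark}
  The sum $\sum_\kappa\Phi(e)(t,\kappa)\,\Phi(\tilde{e})(t,\kappa)$
  records whether $e$ and $\tilde{e}$ are equivalent at $t$. If
  $\eta(e,\tilde{e})$ is the Lebesgue measure of the set of all points
  at which they are equivalent, one has
\[
   \eta(e,\tilde{e})\,=\,\frac{1}{\lambda}
   \sum_{e'\in\varrho(e)}\,\sum_{\tilde{e}'\in\varrho(\tilde{e})}
   \eta(e',\tilde{e}').
\]
  This is the transpose of the system of renormalisation relations for
  the pair correlation coefficients from \cite{BG,BGM}.
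  Eq.~\eqref{eq:reno} is the linear, integer-valued identity behind
  it, which has the advantage that it can be reduced modulo a prime.
\end{remark}

Let $S'=(e'_1,\dots,e'_m)$ be any stack of height $m$, with interval
$J'$. For $t\in J'\cap\Theta$, its entries represent each of the $m$
classes exactly once, so $\sum_i\Phi(e'_i)(t,\kappa)=1$ for all
$\kappa\in K_t$. We can therefore define an element of $\cF$ by
\[
   H_{S'}(t,\kappa)\,=\,\begin{cases}
     \sum_i\Phi(e'_i)(t,\kappa), & \text{if } t\le\max J',\\
     1, & \text{if } t\ge\min J'. \end{cases}
\]
We write $H=H_S$ for our fixed stack, so $v(H)=1$ and $H_{S+z}=x^zH$.

\begin{lemma}\label{lem:H}
  Let\/ $S'=(e'_1,\dots,e'_m)$ be a descendant of\/ $S$ of
  generation\/ $N$. Let\/ $c_{S'}\in\cC$ be the sum, over all\/ $i$,
  of the tiles of\/ $\varrho^N(e_i)$ that lie to the left of\/ $e'_i$.
  Then,
\begin{equation}\label{eq:H}
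   B^NH\,=\,H_{S'}+\Phi(c_{S'}).
\end{equation}
\end{lemma}
\begin{proof}
  Let $J$ and $J'\subset\lambda^NJ$ be the intervals of $S$ and $S'$.
  For $t\ge\min J'$, both $B^NH$ and $H_{S'}$ equal $1$, and no tile
  of $c_{S'}$ covers $t$. For $t\le\max J'$, Eq.~\eqref{eq:reno} shows
  that $B^NH$ agrees with the sum of $\Phi(e)$ over all tiles $e$ of
  the $m$ patches $\varrho^N(e_i)$. The tiles to the right of the
  $e'_i$ do not cover $t$, and the others add up to the right-hand
  side.
\end{proof}

We now restrict our attention to the finitely generated module
\[
   \cN\,=\,\Phi(\cC)+\varLambda H\,\subset\,\cF .
\]

\begin{prop}\label{prop:module}
  The module\/ $\cN$ has the following properties.
\begin{enumerate}
\item It is invariant under\/ $B$.
\item There are a\/ $\QQ$-basis\/ $z_1,\dots,z_d\in L$ of\/
  $\QQ(\lambda)$ and chains\/ $c_1,\dots,c_d$ with
\[
   \Phi(c_i)\,=\,(1-x^{z_i})H
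   \quad\text{and}\quad \delta(c_i)\,=\,m z_i .
\]
\item There is a morphism\/ $\partial\colon\cN\to\varLambda$ with\/
  $\partial\Phi(0,a)=1-x^{\ell_a}$ and\/ $\varepsilon(\partial H)=m$.
\item There is an\/ $H_0\in\cN$ with\/ $\partial H_0=m$ and\/
  $v(H_0)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
  Claim (1) follows from Eq.~\eqref{eq:H} with $N=1$ and $S'=S+w$.

  For (2), put $z_i=\lambda^{i-1}(w'-w)$ and
  $u=(1+\lambda+\dots+\lambda^{i-1})w$. The $z_i$ form a basis, as
  $\lambda$ has degree $d$. Both $S'=S+u$ and $S''=S+u+z_i$ are
  descendants of $S$ of generation $i$. Subtracting the two instances
  of Eq.~\eqref{eq:H} gives $\Phi(c_{S''}-c_{S'})=x^u(1-x^{z_i})H$. In
  each of the $m$ patches, the lengths counted by $c_{S''}$ and
  $c_{S'}$ differ by $z_i$. So $c_i=x^{-u}(c_{S''}-c_{S'})$ has both
  properties.

  For (3), assign to $f\in\cF$ the function
  $t\mapsto\sum_\kappa f(t,\kappa)$ on $\Theta$. For $f=\Phi(z,a)$, it
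  is the indicator function of $[z,z+\ell_a]$. For $f=H$, it counts
  the entries of $S$ whose left endpoint is less than $t$. For any
  $f\in\cN$, we thus get a step function with finitely many jumps, all
  located in $L$, and well defined because $\Theta$ is dense. Let
  $\partial f\in\varLambda$ have the jump at $z$ as its coefficient of
  $x^z$. This map is $\varLambda$-linear and has the stated values. It
  commutes with $B$ because $K_t\to K_{\lambda t}$ is a bijection.

  Finally, $\partial H-m$ lies in $I=\partial\Phi(\cC)$. Write it as
  $\partial\Phi(c_0)$ and take $H_0=H-\Phi(c_0)$.
\end{proof}

\section{Step 3: The $p$-adic limit}\label{sec:limit}

Proposition~\ref{prop:module}(2) provides $d$ relations, whereas $\cC$
has $n$ generators, and $n$ may be much larger than $d$. We now remove
the surplus generators by iterating the renormalisation.

Fix a prime $p$ and the maximal ideal $\fm=p\varLambda+I$ of
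$\varLambda$. A hat denotes $\fm$-adic completion, which is exact on
finitely generated modules \cite[Ch.~10]{AM}. The ring
$R=\widehat{\varLambda}$ is a power series ring in $d$ variables over
$\ZZ_p$, so $R$ and $R/pR$ are local domains. A finitely generated
torsion-free module over a domain embeds into a free module of finite
rank. By Lemma~\ref{lem:torsion} and exactness, $\widehat{\cN}$ is
thus torsion-free over $R$. Likewise, if $\cN_p$ is the image of $\cN$
in $\cF_p$, then $\widehat{\cN_p}$ is torsion-free over $R/pR$.

\begin{lemma}\label{lem:projector}
  For every finitely generated\/ $B$-module\/ $V$, the limit\/
  $E=\lim_{j\to\infty}B^{j!}$ exists on\/ $\widehat{V}$. It is
  additive and idempotent, it commutes with the completion of every
  morphism between such modules, and it satisfies\/ $E(rf)=E(r)E(f)$
  for\/ $r\in R$ and\/ $f\in\widehat{V}$.
\end{lemma}
\begin{proof}
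  Since $B(\fm)\subset\fm$, the map $B$ acts on each of the finite
  sets $V/\fm^kV$. For any self-map of a finite set, the powers with
  exponent $j!$ are eventually constant and idempotent. This defines
  $E$ on the inverse limit, and the other properties are inherited
  from $B^{j!}$.
\end{proof}

In particular, $E$ is a ring endomorphism of $R$, with
$\varepsilon\circ E=\varepsilon$ for the completed augmentation
$\varepsilon\colon R\to\ZZ_p$. Its image $R_0$ is both a subring and a
quotient of $R$. It is thus a local domain, with maximal ideal
$\fm_0=E(\fm R)$.

\begin{prop}\label{prop:padic}
  Assume that\/ $d_p\ge 1$ and that the eventual rank of\/ $M$ over\/
  $\FF_p$ equals\/ $d_p$. Then, $p$ does not divide\/ $m$.
\end{prop}
\begin{proof}
  Put $s=d_p$. We first show that $E\widehat{\cC}$ is generated by $s$
  elements over $R_0$. On $\cC/\fm\cC=\FF_p^{\,n}$, the map $B$ acts
  as $M$, so $E$ acts as a projection of rank $s$. Choose chains
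  $u_1,\dots,u_n$ such that the residues of the first $s$ form a basis
  of its image, and those of the others a basis of its kernel. By
  Nakayama's lemma, the $u_k$ generate $\widehat{\cC}$ over $R$, so
  the $Eu_k$ generate $E\widehat{\cC}$ over $R_0$. For $k>s$, we have
  $Eu_k\in\fm\widehat{\cC}$, and hence
  $Eu_k=E(Eu_k)\in\fm_0E\widehat{\cC}$. By Nakayama's lemma again,
  $Eu_1,\dots,Eu_s$ suffice.

  Next, we use the chains $c_i$ from Proposition~\ref{prop:module}.
  The image of $E$ on $\widehat{L}=L\otimes\ZZ_p$ has rank $s$, by the
  definition of $d_p$. After renumbering, we may thus assume that
  $Ez_1,\dots,Ez_s$ are linearly independent over $\ZZ_p$. Write
  $Ec_i=\sum_{k\le s}r_{ik}Eu_k$ for $i\le s$, with $r_{ik}\in R_0$.
  An application of $\delta$ gives
\[
   m\,Ez_i\,=\sum_{k\le s}\varepsilon(r_{ik})\,\delta(Eu_k).
\]
  The left-hand sides are linearly independent, so the matrix
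  $(\varepsilon(r_{ik}))$ is non-singular. Hence,
  $\Delta=\det(r_{ik})$ is a non-zero element of $R_0$. By Cramer's
  rule, $\Delta\,E\widehat{\cC}$ lies in the $R_0$-span of the $Ec_i$.
  Since $\Phi(Ec_i)=E(1-x^{z_i})\,EH$ and
  $E\widehat{\cN}=\Phi(E\widehat{\cC})+R_0\,EH$, we obtain
\begin{equation}\label{eq:rank-one}
   \Delta\,E\widehat{\cN}\,\subset\,R_0\,EH .
\end{equation}

  It follows that $\partial$ is injective on $E\widehat{\cN}$. Indeed,
  let $f\in E\widehat{\cN}$ with $\partial f=0$, and write
  $\Delta f=r\,EH$. Then, $r\,E(\partial H)=0$. As $E(\partial H)$ has
  augmentation $m\ne 0$ and $R$ is a domain, we get $r=0$. Since
  $\widehat{\cN}$ is torsion-free, this implies $f=0$.

  Because $s\ge 1$, there is a letter $a$ such that
  $\lambda^j\ell_a\notin pL$ for all $j$. Put $y=1-x^{\ell_a}$. The
  map $z\mapsto 1-x^z$ induces an isomorphism from $L/pL$ to
  $\fm/(p\varLambda+\fm^2)$. So no $B^j(y)$ lies in
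  $p\varLambda+\fm^2$, and therefore $E(y)\notin pR$. The elements
  $yH_0$ and $m\,\Phi(0,a)$ of $\cN$ have the same image $my$ under
  $\partial$. By the injectivity just proved, we have
\begin{equation}\label{eq:key}
   E(y)\,EH_0\,=\,m\,E\Phi(0,a) \quad\text{in } \widehat{\cN}.
\end{equation}

  Suppose now that $p$ divides $m$. Then, the right-hand side of
  Eq.~\eqref{eq:key} vanishes in $\widehat{\cN_p}$. This module is
  torsion-free over $R/pR$, so the image of $EH_0$ in it is $0$. On
  the other hand, $v\colon\cN_p\to\FF_p$ is a morphism, with trivial
  actions of $x^z$ and $B$ on $\FF_p$. Its completion gives
  $v(EH_0)=v(H_0)=1$, which is a contradiction.
\end{proof}

We can now drop the assumption that $\varrho$ is proper.

\begin{theorem}\label{thm:main}
  Let\/ $\varrho$ be a primitive, aperiodic inflation rule on the line
  with a PV multiplier, and let\/ $p$ be a prime factor of its
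  coincidence rank. Then, either\/ $d_p=0$ or
\[
   \dim\check{H}^1(\Omega;\FF_p)\,>\,d_p .
\]
\end{theorem}
\begin{proof}
  The coincidence rank, the cohomology and $d_p$ are not affected by
  the passage to a proper rule via Lemma~\ref{lem:proper}, or to a
  power. We are thus in the setting of the previous steps, and $p$
  divides $m$ by Lemma~\ref{lem:rank}. The eventual rank of $M$ over
  $\FF_p$ is at least $d_p$, because $\chi$ divides the characteristic
  polynomial of $M$. If $d_p\ge 1$, equality is excluded by
  Proposition~\ref{prop:padic}. The claim now follows from
  Eq.~\eqref{eq:cohom}.
\end{proof}

\begin{coro}\label{coro:main}
  The coincidence rank of a homological Pisot inflation rule divides a
  power of its multiplier\/ $\lambda$, and hence a power of the norm
  of\/ $\lambda$. If the non-leading coefficients of\/ $\chi$ have no
  common prime factor, and in particular if\/ $\lambda$ is a unit, the
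  tiling flow has pure point spectrum.
\end{coro}
\begin{proof}
  We may assume that $\varrho$ is proper. By Eq.~\eqref{eq:cohom} for
  $\KK=\QQ$, the matrix $M$ has exactly $d$ non-zero eigenvalues, so
  its characteristic polynomial is $X^{n-d}\chi(X)$. Therefore,
  $\dim\check{H}^1(\Omega;\FF_p)=d_p$ for every $p$. By
  Theorem~\ref{thm:main}, each prime factor $p$ of $\crk$ has $d_p=0$.
  This condition is the same for all powers of $\lambda$, and it means
  that $p$ divides all non-leading coefficients of $\chi$. All claims
  follow, the last one via Proposition~\ref{prop:known}(1).
\end{proof}

\begin{remark}
  For the PV root of $X^2-3X-2$, the coincidence rank conjecture would
  still allow any power of $2$, whereas Corollary~\ref{coro:main}
  gives pure point spectrum. Theorem~\ref{thm:main} also applies to
  rules that are not homological Pisot. However, it only yields one
  extra dimension in cohomology. We do not know whether Barge's bound
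  $2d-1$ from \cite{Ba15} extends to coincidence ranks other than $2$.
\end{remark}

\section{Examples: Twisted extensions without extra cohomology}
\label{sec:examples}

It remains to see that the primes with $d_p=0$ do occur. As in
\cite{BBJS}, we use finite covers of a given inflation. The bar swap
of \cite{BG} is replaced by the action of a large alternating group,
which leaves enough room to cancel all additional cohomology.

\subsection{General setup}

Let $q\ge 9$, and let the alternating group $G=A_q$ act on
$\{1,\dots,q\}$ from the right. The permutation matrices, with
$\pi(g)_{ji}=1$ for $i=jg$, define a ring homomorphism
$\pi\colon\ZZ[G]\to\Mat(q,\ZZ)$. Let $\cK$ be its kernel, and let
$\cM$ be the ring of integer matrices whose row and column sums are
all equal. The matrix with all entries $1$ is called $\JJ$.

\begin{lemma}\label{lem:group}
  One has\/ $\pi(\ZZ[G])=\cM$ and\/ $\cK=\sum_{g\in G}\cK\,(g-1)$.
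\end{lemma}
\begin{proof}
  After adding a multiple of $\JJ$, any element of $\cM$ is
  non-negative, and thus a sum of permutation matrices by
  K\H{o}nig's theorem. For the first claim, it is therefore enough to
  find one transposition matrix in $\pi(\ZZ[G])$. Let $1-Q_{ij}$ be
  the matrix of $(i\,j)$, and calculate modulo the additive group
  $\pi(\ZZ[G])$. For disjoint pairs,
  $Q_{ij}+Q_{kl}=1-\pi\bigl((i\,j)(k\,l)\bigr)\equiv 0$. This gives
  $2Q_{12}\equiv 0$ and $Q_{12}\equiv Q_{13}\equiv Q_{23}$. With
  $g=(1\,2\,3)$, we also have
  $Q_{12}+Q_{13}+Q_{23}=2-\pi(g)-\pi(g^2)\equiv 0$, whence
  $Q_{12}\equiv 0$.

  The second claim says that $H_0(G;\cK)=0$ for the right action of
  $G$; see \cite[Ch.~III]{Brown} for the homological facts used here.
  Elements of $\cK$ have augmentation $0$, so the map from
  $H_0(G;\cK)$ to $H_0(G;\ZZ[G])=\ZZ$ vanishes, and $H_0(G;\cK)$ is a
  quotient of $H_1(G;\cM)$. Let $P=\ZZ^q$ be the permutation module,
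  and $P_0$ the submodule of vectors with sum $0$. A matrix in $\cM$
  with rows $r_1,\dots,r_q$ is freely specified by $r_1\in P$ and
  $r_j-r_1\in P_0$ for $1<j<q$, so $\cM\simeq P\oplus P_0^{\,q-2}$. By
  Shapiro's lemma, $H_i(G;P)=H_i(A_{q-1};\ZZ)$, which vanishes for
  $i=1$ because $A_{q-1}$ is perfect. The sequence
  $0\to P_0\to P\to\ZZ\to 0$ then identifies $H_1(G;P_0)$ with the
  cokernel of $H_2(A_{q-1};\ZZ)\to H_2(A_q;\ZZ)$. By Schur's theorem
  \cite{Schur}, both groups have order $2$, and the non-trivial double
  cover of $A_q$ does not split over $A_{q-1}$. So the map is onto,
  and $H_1(G;\cM)=0$.
\end{proof}

We take the alphabet $\cB=\{1,\dots,d\}\times G$. A letter $b=(s,g)$
has \emph{type} $s$ and \emph{twist} $g_b=g$, and we put $o=(1,1_G)$.
The twist of a word is the product of the twists of its letters. Let
$\Gamma$ be the graph with vertices $1,\dots,q$ and an edge $(b,j)$
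from $j$ to $jg_b$ for each $b$ and $j$. Every element of the free
group on $\cB$ lifts to a unique path in $\Gamma$ from any given
vertex. Since $G$ is perfect and transitive, some product of
commutators lifts to a path from $1$ to $j$. Let $\tau_j$ be this
path, viewed as an integer combination of edges. For each $b$, the
coefficients of the edges $(b,i)$ in $\tau_j$ add up to $0$.

\subsection{Constructing the inflation}

Let $\lambda$ be a PV number of degree $d$, and assume that $q$
divides a power of $\lambda$. On $\ZZ[\lambda]\otimes\RR$,
multiplication by $\lambda$ has an eigenvector for the eigenvalue
$\lambda$ on which the functional induced by
$\ZZ[\lambda]\subset\RR$ is positive. Surround it by a rational cone
on which this functional is still positive, and subdivide that cone
into unimodular ones. As the eigenvector lies in no rational
hyperplane, it is interior to one of them. In the corresponding basis
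of $\ZZ[\lambda]$, multiplication by $\lambda$ is an integer matrix
$A$ with positive left and right eigenvectors for $\lambda$. So, all
entries of $A^k$ tend to $+\infty$, and they are divisible by $q$ for
large $k$.

\begin{lemma}\label{lem:words}
  For large\/ $k$, there are cycles\/ $U_1,\dots,U_d$ in\/ $\Gamma$
  and a substitution\/ $\sigma$ on\/ $\cB$ with the following
  properties, for every letter\/ $c=(t,g)$.
\begin{enumerate}
\item The word\/ $\sigma(c)$ has twist\/ $g$, begins and ends with\/
  $o$, and contains exactly\/ $(A^k)_{st}$ letters of type\/ $s$.
\item The lift of\/ $\sigma(c)$ from\/ $j$ passes through all edges
  of\/ $\Gamma$, and the sum of its edges is\/
  $U_t+\tau_{jg}-\tau_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
  Let $Y_b$ be the matrix whose $(j,i)$ entry is the coefficient of
  $(b,i)$ in $\tau_j$. For $g\in G$, put $X_b=(\pi(g)-1)Y_b$, so that
  row $j$ of $X_b$ lists the corresponding coefficients of
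  $\tau_{jg}-\tau_j$. All row and column sums of $X_b$ vanish. Since
  $\tau_{jg}-\tau_j$ leads from $j$ to $jg$, we have
  $\sum_bX_b(\pi(g_b)-1)=\pi(g)-1$. By the first part of
  Lemma~\ref{lem:group}, each $X_b$ has a preimage $\widetilde{X}_b$
  in $\ZZ[G]$. By the second part, we can correct these preimages by
  elements of $\cK$ to achieve
\begin{equation}\label{eq:fox}
   \sum_{b\in\cB}\widetilde{X}_b\,(g_b-1)\,=\,g-1 .
\end{equation}
  Fix such a choice for each $g\in G$, and a preimage
  $\widetilde{\JJ}$ of $\JJ$. Put $\varSigma=\sum_{h\in G}h$, so that
  $\pi(\varSigma)=(\lvert G\rvert/q)\,\JJ$.

  We now choose elements $W_{b,t}\in\ZZ[G]$ that do not depend on $g$.
  If $g_b\ne 1_G$, let $W_{b,t}=N\varSigma$ for a fixed large integer
  $N$. If $b=(s,1_G)$, let $W_{b,t}=N'\varSigma+r\widetilde{\JJ}$ with
  $0\le r<\lvert G\rvert/q$. Here, $N'$ and $r$ are chosen so that the
  augmentations of the $W_{b,t}$ with $b$ of type $s$ add up to
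  $(A^k)_{st}$. This is possible because $q$ divides $(A^k)_{st}$ and
  $\lvert G\rvert$, while $\widetilde{\JJ}$ has augmentation $q$. If
  first $N$ and then $k$ are large enough, all coefficients of
  $D_b=\widetilde{X}_b+W_{b,t}$ are at least $2$. The $D_b$ still
  satisfy Eq.~\eqref{eq:fox}.

  Consider the directed graph with vertex set $G$ in which the number
  of edges with label $b$ from $h$ to $hg_b$ is the coefficient of $h$
  in $D_b$. It is connected, and Eq.~\eqref{eq:fox} is the degree
  condition for an Euler path from $1_G$ to $g$. We may let this path
  begin and end with a loop labelled $o$. Let $\sigma(c)$ be its
  sequence of labels; this is the classical way to find a word with
  prescribed Fox derivatives \cite{Fox}. Property (1) holds because
  the $\widetilde{X}_b$ have augmentation $0$.

  The lift of $\sigma(c)$ from $j$ uses the edge $(b,i)$ exactly
  $\pi(D_b)_{ji}>0$ times. We have $\pi(W_{b,t})=w_{b,t}\,\JJ$ with
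  integers $w_{b,t}$. So, (2) holds with the cycles
  $U_t=\sum_bw_{b,t}\sum_i(b,i)$.
\end{proof}

Let $\widetilde{\sigma}$ be the substitution on the edges of $\Gamma$
that sends $(c,j)$ to the lift of $\sigma(c)$ from $j$. It defines a
self-map of $\Gamma$ that fixes all vertices. By
Lemma~\ref{lem:words}, it is primitive with multiplier $\lambda^k$,
and the natural length of a tile depends on its type only.

\subsection{Cohomology and coincidence rank}

The words were chosen so that the terms $\tau_{jg}-\tau_j$ cancel
along every cycle. This has the following consequence.

\begin{theorem}\label{thm:converse}
  Let\/ $\lambda$ be a PV number and\/ $q\ge 2$ an integer. Then, $q$
  divides the coincidence rank of some homological Pisot inflation
  rule whose multiplier is a power of\/ $\lambda$ if and only if\/ $q$
  divides a power of\/ $\lambda$.
\end{theorem}
\begin{proof}
  Necessity is Corollary~\ref{coro:main}. For sufficiency, we may
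  replace $q$ by $q^4$ and thus assume $q\ge 9$. Let $\Omega$ and
  $\widetilde{\Omega}$ be the hulls of $\sigma$ and
  $\widetilde{\sigma}$. Every lift of a word $\sigma^N(c)$ is legal
  for $\widetilde{\sigma}$, so each tiling in $\Omega$ has exactly $q$
  lifts in $\widetilde{\Omega}$.

  If $c\ne c'$ have the same type, the words $\sigma^N(c)$ and
  $\sigma^N(c')$ have equal length but different twists, and both can
  follow $\sigma^{N-1}(o)$. There are thus arbitrarily long legal
  words with two continuations, so $\sigma$ and $\widetilde{\sigma}$
  are aperiodic.

  At any vertex $j$ between two supertiles, both adjacent tiles are
  $(o,j)$. So $\widetilde{\sigma}$ forces its border, and
  $\widetilde{\Omega}$ is the inverse limit of $\Gamma$ under
  $\widetilde{\sigma}$, as in \cite{AP}. By Lemma~\ref{lem:words}(2),
  $\widetilde{\sigma}$ maps $H_1(\Gamma;\QQ)$ into the span of
  $U_1,\dots,U_d$. The cycle $U_t$ contains $(A^k)_{st}$ edges of type
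  $s$. Hence, the $U_t$ are linearly independent and
  $\widetilde{\sigma}(U_t)=\sum_s(A^k)_{st}U_s$. The eventual rank on
  $H_1(\Gamma;\QQ)$ is therefore $d$, and $\widetilde{\sigma}$ is
  homological Pisot.

  Finally, let $T^{*}_j$ be the lift of $T^{*}\in\Omega$ with vertex
  $j$ at the origin, and let $f$ be a continuous eigenfunction on
  $\widetilde{\Omega}$ with frequency $\xi$. As in the proof of
  Lemma~\ref{lem:rank}, we compare the two endpoints of a tile $(b,j)$
  of length $\ell_b$ under inflation, and find
\[
   \frac{f(T^{*}_{jg_b})}{f(T^{*}_j)}\,=\lim_{N\to\infty}
   \ee^{2\pi\ii\xi\lambda^{kN}\ell_b}.
\]
  The right-hand side depends on the type of $b$ only, and the
  left-hand side equals $1$ for $g_b=1_G$. Since $G$ is transitive,
  $f$ has the same value at all $q$ lifts of $T^{*}$. By the
  minimality of $\Omega$ and continuity, the same holds for the $q$
  lifts of any tiling in $\Omega$. Each fibre in $\widetilde{\Omega}$
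  is thus a disjoint union of sets with $q$ elements, and $q$ divides
  the coincidence rank.
\end{proof}

\begin{remark}
  Theorem~\ref{thm:converse} determines the possible divisors of the
  coincidence rank, but not which integers occur as its exact value.
  In particular, it characterises the PV numbers $\lambda$ for which
  all homological Pisot rules with a power of $\lambda$ as multiplier
  have pure point spectrum. They are precisely those for which the
  non-leading coefficients of $\chi$ have no common prime factor.
\end{remark}

\end{document}
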